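\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{defn}[subsection]{Definition}

\newcommand{\nc}{\newcommand}
\nc{\ssec}{\subsection}
\nc{\on}{\operatorname}
\nc{\wt}{\widetilde}
\nc{\ol}{\overline}
\nc{\Bun}{\on{Bun}}
\nc{\Av}{\on{Av}}
\nc{\Gr}{\on{Gr}}
\nc{\Sph}{\on{Sph}}
\nc{\Rep}{\on{Rep}}
\nc{\Hom}{\on{Hom}}
\nc{\Aut}{\on{Aut}}
\nc{\He}{\on{H}}
\nc{\bH}{\mathbf H}
\nc{\D}{\on{D}}
\nc{\Pv}{\on{P}}
\nc{\Pd}{\on{P}_{degen}}
\nc{\Pt}{\wt{\on{P}}}
\nc{\hl}{\overset{\leftarrow}h}
\nc{\hr}{\overset{\rightarrow}h}
\nc{\tbox}{\,\wt{\boxtimes}\,}
\nc{\cG}{\check G}
\nc{\Ql}{\ol{\mathbb Q}_\ell}
\nc{\Fl}{\ol{\mathbb F}_\ell}
\nc{\Fp}{\ol{\mathbb F}_p}
\nc{\Fq}{\mathbb F_q}
\nc{\bA}{\mathbb A}
\nc{\bV}{\mathbf V}
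\nc{\sT}{\mathsf T}
\nc{\cA}{\mathcal A}
\nc{\cB}{\mathcal B}
\nc{\cC}{\mathcal C}
\nc{\cF}{\mathcal F}
\nc{\G}{\mathcal G}
\nc{\cH}{\mathcal H}
\nc{\cI}{\mathcal I}
\nc{\cK}{\mathcal K}
\nc{\cL}{\mathcal L}
\nc{\cO}{\mathcal O}
\nc{\cP}{\mathcal P}
\nc{\cQ}{\mathcal Q}
\nc{\cR}{\mathcal R}
\nc{\cS}{\mathcal S}
\nc{\cT}{\mathcal T}
\nc{\cW}{\mathcal W}
\nc{\cX}{\mathcal X}
\nc{\cY}{\mathcal Y}

\title[Vanishing of ramified averaging functors]
{On the vanishing of averaging functors\\ with arbitrary ramification}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\section*{Introduction}

\ssec{}

Let $X$ be a smooth projective connected curve of genus $g$ over an algebraically
closed field $k$ of characteristic $p\geq 0$. To a local system $E$ on $X$, Frenkel,
Gaitsgory and Vilonen \cite{FGV} attached functors $\Av^d_E$ acting on sheaves on the
stack of rank $n$ bundles. They are geometric counterparts of the coefficients of a
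Rankin--Selberg $L$-function. Gaitsgory \cite{Ga1} proved the conjecture of \cite{FGV}
that $\Av^d_E=0$ when $E$ is irreducible of rank $m>n$ and $d>(2g-2)mn$. The
characteristic of the coefficient field had to be $0$ or greater than $d$.

Here we prove a ramified form of this theorem. Let $S\subset X$ be a finite set,
$U=X-S$, and $N=\sum_{x\in S}N_x\cdot x$ a divisor with $N_x\geq0$. Let $E$ be a local
system of rank $m$ on $U$, with slopes $s_{x,1},\dots,s_{x,m}$ at $x\in S$. Let $G$ be
a connected reductive group and $V$ an $n$-dimensional representation of the dual group
$\cG$. These data define functors $\Av^d_{E,V}$ on the stack of $G$-bundles with
level $N$ structure. Put
\begin{equation}\label{bound}
d_0=n\cdot\Bigl(m\,(2g-2+|S|)+\sum_{x\in S}\sum_{i=1}^m\max(s_{x,i},\,N_x-1)\Bigr).
\end{equation}

Theorem \ref{main} says that \emph{$\Av^d_{E,V}$ annihilates all constructible
complexes when $d>d_0$}. Its hypothesis is that no irreducible subquotient of $E^*$
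is a subquotient of $V_\sigma$, for any $\cG$-local system $\sigma$ on a dense open
subset of $U$. This holds, for instance, if all irreducible subquotients of $E$ have
rank $>n$.

The ramification of $E$, the level $N$ and the characteristic $p$ are arbitrary. The
coefficients are $\Ql$ or $\Fl$ for any $\ell\neq p$, including $\ell=2$. For $p>0$
the bound is exact if $N$ is reduced or if no weight of $V$ is divisible by $p$
(Theorem \ref{optimal}). In particular, for the standard representation of $GL_n$ it
is exact at every level.

There are three limitations. With $\Fl$-coefficients we require $V$, but not $E$, to
come from characteristic $0$. The hypothesis on $E$ does not take the level into
account. Finally, we work only with \'etale sheaves and say nothing about D-modules.

\ssec{}

Several extensions of \cite{Ga1} are known. In \cite{Ga2}, Gaitsgory treated
unramified local systems and $GL_n$ with coefficients of characteristic $\ell>2n$, and
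sketched the case $\ell\neq2$. Lysenko \cite{Ly} defined averaging functors for certain
other groups and stated a vanishing conjecture for them. Heinloth \cite{He} proved a
vanishing theorem for local systems of rank $\leq3$ with indecomposable unipotent
ramification. His functors also modify bundles at the marked points, so they are not
literally among ours.

Vanishing statements also follow from the existence of a spectral action. Such an
action is known for D-modules without level structure \cite{Ga3} and with tame level
structure \cite{Fa}. It is also known for sheaves with nilpotent singular support, in
the Betti setting with tame level structure \cite{NY} and in the unramified
$\ell$-adic setting \cite{AGKRRV}. None of these results covers wild ramification.

\ssec{}

We keep the outer frame of \cite{Ga1}: a complex is shown to be perverse, and it then
vanishes because its stalks have Euler characteristic zero.

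We prove perversity only for $\Av^d_{E,V}(\delta_b)$, up to a shift, where $b$ is a
point with automorphism group of largest dimension among those where vanishing fails.
For such $b$ the functor does not distinguish the $!$- and $*$-extensions from $b$. The
$!$-extension gives a lower bound on perverse degrees, because Hecke correspondences are
affine. This use of affineness is due to Sawin--Templier \cite{ST} and Beraldo \cite{Be}.

The $*$-extension gives the upper bound. As in \cite{Ga1}, we pass to a quotient
category where Hecke functors are exact. We build it by Iwahori--Whittaker averaging at
one point, following F{\ae}rgeman--Raskin \cite{FR}, and use tilting modules to allow
modular coefficients. The symmetric group argument of \cite{Ga1} is replaced by a
Tannakian one, which is insensitive to $\ell$. It shows that a failure of the upper
bound produces a $\cG$-local system $\sigma$ of the forbidden kind.

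The Euler characteristics depend only on the rank and the wild ramification of $E$. We
may therefore replace $E$ by an arithmetic local system, for which they are controlled
by the theorems of L.~Lafforgue and V.~Lafforgue.

\ssec{}

Sect. \ref{statement} contains the definitions and the statements. In
Sect. \ref{strategy} we deduce the vanishing from Theorems \ref{right exact} and
\ref{Euler}. The first of these is proved in Sect. \ref{Tannakian}, using a quotient
category constructed in Sect. \ref{quotient}. The second is proved in
Sect. \ref{sect Euler}, using a bound on slopes established in the Appendix.
Sect. \ref{sect optimal} treats optimality.

\ssec{Conventions}

The coefficient field $\Lambda$ is $\Ql$ or $\Fl$, with $\ell\neq p$. For a stack
$\cY$ locally of finite type, $\D(\cY)$ is the category of constructible complexes
that are bounded on each open substack of finite type. Unless stated otherwise,
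$\D^{\leq0}$, $\D^{\geq0}$ and $h^i$ refer to the perverse t-structure, whose heart is
$\Pv(\cY)$. Tate twists are omitted, and ULA means universally locally acyclic.

Slopes are counted with multiplicity, and tame sheaves have slope $0$. We write
$\Gamma^d(W)=(W^{\otimes d})^{\Sigma_d}$. We assume $m,n>0$.

\section{The theorem}\label{statement}

\ssec{Hecke functors}

Let $\Bun=\Bun_{G,N}$ be the stack of $G$-bundles on $X$ trivialized along $N$. Let
$Z$ be a scheme of finite type with a map $z\mapsto D_z$ to a symmetric power
$U^{(d)}$, and let $\Gr_Z$ be the corresponding Beilinson--Drinfeld Grassmannian. We
denote by $\Sph(Z)$ the bounded derived category of sheaves on $\Gr_Z$ that are
equivariant under the group of jets along $D_z$ and have support of finite type.

The Hecke stack $\cH_Z$ classifies $(z,b',b,\beta)$, where $b',b\in\Bun$ and $\beta$
is an isomorphism between them away from $D_z$ respecting the level structures. Let
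$s,\hl,\hr$ be the maps giving $z,b',b$. Locally on $Z\times\Bun$, the map
$s\times\hr$ is the projection from $\Gr_Z\times\Bun$. Hence $\cT\in\Sph(Z)$ and
$\cF\in\D(\Bun)$ have a twisted product $\cT\tbox\cF$, which is perverse if both
factors are. Put
$$\He(\cT,\cF)=(s\times\hl)_!(\cT\tbox\cF)\in\D(Z\times\Bun),\qquad
\cT\star\cF=\hl_!(\cT\tbox\cF)\in\D(\Bun).$$
We also write $\star$ for the convolution
$\Sph(U^{(a)})\times\Sph(U^{(a')})\to\Sph(U^{(a+a')})$, so that
$(\cT\star\cT')\star\cF=\cT\star(\cT'\star\cF)$.

\ssec{}

The objects of $\Sph(Z)$ whose fibers over $Z$ are perverse form the heart of a
t-structure, the \emph{relative} one \cite[Theorem 1.1]{HS}. Denote this heart by
$\Sph(Z)^\heartsuit$. Convolution is exact for the relative t-structures.

We use the geometric Satake equivalence in its fusion form \cite{MV,BR}. It attaches
to $W\in\Rep(\cG^I)$ an object $\cS_W\in\Sph(U^I)^\heartsuit$, ULA over $U^I$,
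compatibly with convolution, permutations and restriction to diagonals. Let $P$ be a
parabolic with Levi quotient $M$. The constant term functor $\on{CT}_P$ is
$*$-pull-back to the Grassmannian of $P$ followed by $!$-push-forward to that of $M$,
with the usual shift on each component. It is exact for the relative t-structures, and
it sends $\cS_W$ to $\cS_{W|\check M^I}$ compatibly with permutations.

For $W\in\Rep(\cG)$ and $x\in U$, let $W_x$ be the fiber of $\cS_W$ at $x$, and put
$\He_{W,x}(\cF)=W_x\star\cF$.

Let $\on{sym}:\Gr_{U^d}\to\Gr_{U^{(d)}}$ be the natural finite map. Define
$$\cA^d=\on{sym}_*(\cS_{V^{\boxtimes d}}\otimes E^{\boxtimes d}),\qquad
\cL^d=\cL^d_{E,V}=(\cA^d)^{\Sigma_d},$$
with invariants taken in the abelian category $\Sph(U^{(d)})^\heartsuit$. Write
$\bV_x=E_x\otimes V$.

\begin{lem}\label{Laumon}
{\em(1)} The fiber of $\cL^d$ at $\sum_{i=1}^r d_ix_i$, with the $x_i$ distinct,
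corresponds to the representation $\boxtimes_i\,\Gamma^{d_i}(\bV_{x_i})$ of $\cG^r$.

\noindent{\em(2)} $\cL^a\star\cL^{a'}=(\cA^{a+a'})^{\Sigma_a\times\Sigma_{a'}}$ and
$W_x\star\cL^d\simeq\cL^d\star W_x$.

\noindent{\em(3)} $\on{CT}_P(\cL^d_{E,V})\simeq\cL^d_{E,V|\check M}$.

\noindent{\em(4)} The objects $\cL^d[d]$ and $W_x\star\cL^d[d]$ are perverse. The
former is the intermediate extension of its restriction to the locus of reduced divisors.
\end{lem}

\begin{proof}
Restriction to fibers, convolution and $\on{CT}_P$ are exact, so they commute with
invariants. This gives (1)--(3).

Let $\omega:\Sph(Z)\to\D(Z)$ be the constant term for a Borel subgroup, followed by
push-forward to $Z$. It is exact and conservative on each fiber. By Braden's theorem in
families \cite{Ri}, it commutes with both $*$- and $!$-restriction to subschemes of
$Z$. Given an object, stratify $Z$ by smooth strata over which these restrictions are
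ULA. On each stratum the relative and absolute t-structures then differ by a shift.
Thus $\omega$ detects the inequalities that define perverse sheaves and intermediate
extensions from open subsets of $Z$.

Now $\omega(\cL^d)$ is the symmetric power $(E\otimes V)^{(d)}$. \'Etale locally, this
is a sum of direct images of constant sheaves under finite maps
$\prod_jU^{(a_j)}\to U^{(d)}$ with $\sum a_j=d$. Its shift by $d$ is therefore a
perverse intermediate extension. Convolution with $W_x$ tensors it with $W$.
\end{proof}

Suppose $E$ and $V$ are replaced by lattices over the ring of integers $\cO$ of an
$\ell$-adic field. The same definition then gives an $\cO$-sheaf. By (1), its formation
commutes with inverting $\ell$ and with reduction modulo the maximal ideal.

\ssec{}

The \emph{averaging functor} is
$$\Av^d=\Av^d_{E,V}:\D(\Bun)\to\D(\Bun),\qquad\cF\mapsto\cL^d[d]\star\cF.$$
It commutes with all $\He_{W,x}$, by Lemma \ref{Laumon}(2). Let $G=GL_n$, let
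$S=\emptyset$, and let $V$ correspond to upper modifications of length one. Then
Lemma \ref{Laumon}(4) identifies $\cL^d[d]$ with the shifted pull-back of Laumon's
sheaf, and $\Av^d$ with the functor of \cite{FGV,Ga1}.

For a point $b:\on{Spec}k\to\Bun$, let $\delta_b=b_!\Lambda$. Put
$\cK^d=(\hl\times\hr)_!\cL^d[d]$. Its stalk $\cK^d(b',b)$ is the stalk of
$\Av^d(\delta_b)$ at $b'$. The stalk of $\Av^d(\cF)$ at $b'$ is
$R\Gamma_c(\Bun,\cK^d(b',-)\otimes\cF)$, which proves:

\begin{lem}\label{kernel}
If $\Av^d(\delta_b)=0$ for each $b$ at which $\cF$ has a non-zero stalk, then
$\Av^d(\cF)=0$.
\end{lem}

On a Hecke eigensheaf with eigenvalue $\sigma$, the functor $\Av^d$ is the tensor
product with $R\Gamma_c(U^{(d)},(E\otimes V_\sigma)^{(d)})[d]$. If
$E\otimes V_\sigma$ has compactly supported cohomology only in degree $1$, this is the
$d$-th exterior power of that cohomology. This motivates the following condition.

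\begin{defn}
An irreducible local system $E_0$ on $U$ {\em occurs in $V$} if there are a dense open
$U_0\subset U$ and a continuous homomorphism $\sigma:\pi_1(U_0)\to\cG(\Lambda)$ such
that $E_0^*|_{U_0}$ is a subquotient of $V_\sigma$. We call $E$ {\em disjoint from
$V$} if none of its irreducible subquotients occurs in $V$.
\end{defn}

Disjointness is preserved when we shrink $U$ or restrict $V$ to a Levi subgroup. It
depends only on the monodromy group of $E$, by the next lemma.

\begin{lem}\label{monodromy}
Let $E$ be irreducible, with monodromy group $\Pi\subset GL(E_y^*)$. Then $E$ occurs
in $V$ if and only if $E_y^*$ can be identified with a subquotient of $V|_H$, for a
closed subgroup $H\subset\cG$, so that the image of $H(\Lambda)$ contains $\Pi$.
\end{lem}

\begin{proof}
Given $\sigma$, take for $H$ the Zariski closure of its image.

Conversely, after shrinking $H$ we may assume that it maps onto the Zariski closure
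$\ol\Pi$. We claim that a profinite subgroup of $H(\Lambda)$ maps onto $\Pi$. For
$\Lambda=\Fl$ this holds because $\Pi$ is finite and $H(\Lambda)$ is locally finite.

For $\Lambda=\Ql$ the group $\ol\Pi$ is reductive, so we may replace $H$ by a maximal
reductive subgroup. Choose a connected normal subgroup $H_1$ mapping isogenously onto
the identity component of $\ol\Pi$. Choose also a finite subgroup of $H/H_1$ that meets
every component. Its preimage in $H$ maps onto $\ol\Pi$ with finite kernel, and the
preimage of $\Pi$ in this group is profinite.

The fundamental group of an affine curve $U_0$ is a projective profinite group. Hence
$\pi_1(U_0)\to\Pi$ lifts to the required $\sigma$.
\end{proof}

\begin{thm}\label{main}
Let $E$ be disjoint from $V$. If $\Lambda=\Fl$, assume that $V$ is the reduction of a
lattice in a representation of characteristic $0$. Then $\Av^d_{E,V}$ is the zero
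functor on $\D(\Bun_{G,N})$ for every $d>d_0$, where $d_0$ is given by \eqref{bound}.
\end{thm}

By pull-back, the same holds for the level structure defined by any subgroup of
$G(\cO_N)$. By Nakayama's lemma applied to $\cK^d$, it holds with $\cO$-coefficients
if the reduction of $E$ is disjoint from that of $V$.

\begin{thm}\label{optimal}
Let $p>0$. Assume that $N$ is reduced, or that no weight of $V$ is divisible by $p$ in
the weight lattice of $\cG$. Then $\Av^d_{E,V}\neq0$ for $0\leq d\leq d_0$.
\end{thm}

\begin{cor}
Let $p>0$, $G=GL_n$, and let $V$ be the standard representation or its dual. Suppose
that all irreducible subquotients of $E$ have rank $>n$. Then, for every level $N$ and
every $\ell\neq p$, we have $\Av^d_{E,V}=0$ if and only if $d>d_0$.
\end{cor}

\section{Strategy of the proof}\label{strategy}

\ssec{}

We first reduce Theorem \ref{main} to the case $k=\Fp$, by the method of
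\cite[6.1]{BBD}. By Lemma \ref{kernel} it suffices to treat one stalk
$\cK^d(b',b)=R\Gamma_c(Y,\cL^d)[d]$, where $Y$ is a scheme of finite type.

If $\Lambda=\Ql$, choose lattices in $E$ and $V$. Let $\wt U\to U$ be a connected
Galois cover trivializing the reduction of $E$. Spread out $X,S,N,\wt U,b,b'$ over a
regular finitely generated $\mathbb Z[1/\ell]$-algebra $R\subset k$. After enlarging
$R$, we may assume the following. The curve $\wt U$ is the complement of an \'etale
divisor in a smooth proper curve with geometrically connected fibers. The ramification
filtrations of $\wt U/U$ are the same in all fibers. The direct image with compact
supports of the reduction of $\cL^d$ from $Y$ to $\on{Spec}R$ is lisse.

The group $\pi_1(\wt U)$ acts on $E$ through a pro-$\ell$ group. By Grothendieck's
specialization theorem, $E$ extends over the strict henselization of $R$ at a closed
point. Its special fiber has the same monodromy group and the same slopes, so it is
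disjoint from $V$ and has the same $d_0$. The construction of $\cL^d$ commutes with
base change. Hence $R\Gamma_c(Y,\cL^d)$ is the same in the generic and special fibers.

From now until the end of Sect. \ref{sect Euler}, we assume $k=\Fp$.

\ssec{}

Call $\cF\in\D(\Bun)$ \emph{Hecke-connective} if
$\He_{W_1,x_1}\circ\dots\circ\He_{W_r,x_r}(\cF)\in\D^{\leq0}$ for all $r\geq0$, all
$W_i\in\Rep(\cG)$ and all $x_i\in U$. We will deduce Theorem \ref{main} from two
results.

\begin{thm}\label{right exact}
If $E$ is disjoint from $V$, then $\Av^d_{E,V}$ preserves Hecke-connective objects for
every $d\geq0$.
\end{thm}

\begin{thm}\label{Euler}
Let $V$ come from characteristic $0$. Suppose that $S$ contains two distinct points
$y_1,y_2$ at which $E$ is unramified, and that $N_{y_1}=0$. Then for $d>d_0$ all
stalks of $\cK^d$ have Euler characteristic zero.
\end{thm}

We also need two geometric facts.

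\begin{prop}\label{affine}
Let $b\in\Bun(k)$. Let $\iota:\cY\to\Bun$ be either the map $b$ or, if $N\neq0$, the
locally closed embedding $\on{pt}/\Aut(b)\to\Bun$. Let $\G\in\Pv(\cY)$, and let
$\cT\in\Sph(Z)$ be perverse. Then
$$\He(\cT,\iota_!\G)\in\D^{\geq0},\qquad\He(\cT,\iota_*\G)\in\D^{\leq0}.$$
In particular, $\iota_*\G$ is Hecke-connective. If $U$ is affine, then
$\He_{W,x}\Av^d(\iota_!\G)\in\D^{\geq0}$.
\end{prop}

\begin{proof}
Let $\cH'\subset\cH_Z$ be the support of $\cT$. The map
$\cH'\to Z\times\Bun\times\Bun$ is affine. Indeed, embed $G$ into a general linear
group. On $\cH'$, both $\beta$ and $\beta^{-1}$ are maps of vector bundles with poles
of bounded order along $D_z$. Such pairs of maps form a scheme affine over the base. To
be mutually inverse, and to respect the $G$-structures and level structures, are closed
conditions.

We claim that the map $f:\cH'\times_{\Bun}\cY\to Z\times\Bun$ induced by $s\times\hl$
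is affine. This is now clear if $\cY$ is an affine scheme. In the second case, choose
$x$ in the support of $N$ and put $N'=N+rx$. For large $r$, the group $\Aut(b)$ embeds
into the unipotent group $G'=\ker(G(\cO_{N'})\to G(\cO_N))$. The preimage of $\cY$ in
$\Bun_{G,N'}$ is $G'/\Aut(b)$, which is an affine scheme. Modifications take place away
from $x$. So the base change of $f$ to $Z\times\Bun_{G,N'}$ is the analogous map for
the level $N'$ and this affine scheme, and the claim follows.

The map $s\times\hl$ is proper on $\cH'$. By the K\"unneth formula, the two objects in
question are $f_!$ and $f_*$ of the perverse sheaf $\cT\tbox\G$, so Artin's theorem
applies. For the last assertion use Lemma \ref{Laumon}(4) and the affineness of $U^{(d)}$.
\end{proof}

\ssec{}\label{parabolic}

Let $P$ be a parabolic with Levi quotient $M$, and consider
$$\Bun_{G,N}\overset{\mathfrak p}\longleftarrow\Bun_{P,N}
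\overset{\mathfrak q}\longrightarrow\Bun_{M,N}.$$
Let $b_P\in\Bun_{P,N}(k)$ have images $b$ and $b_M$. Each modification of $b$ inherits
a unique reduction to $P$. Thus the space of modifications of $b$ is stratified by the
spaces of modifications of $b_P$ of given degree $\theta\in\pi_1(M)$. Let $\G^\theta$
be the $!$-direct image of $\cL^d[d]$ from such a stratum to $\Bun_{P,N}$.

Then $\Av^d_{E,V}(\delta_b)$ is a finite iterated extension of the objects
$\mathfrak p_!\G^\theta$. By Lemma \ref{Laumon}(3), the object
$\Av^d_{E,V|\check M}(\delta_{b_M})$ is a direct sum of shifts of the
$\mathfrak q_!\G^\theta$.

\begin{lem}\label{bounded}
Suppose that $\Av^d_{E,V|\check M}=0$ for all proper Levi subgroups $M$. Then
$\dim\Aut(b)$ is bounded on the set of $b$ with $\Av^d_{E,V}(\delta_b)\neq0$.
\end{lem}

\begin{proof}
By reduction theory \cite{Ha}, there is a constant $c_0$ such that every $G$-bundle has
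a Borel reduction in which all simple roots have degree $\geq-c_0$. If these degrees
are also $\leq c$, then $\dim\Aut(b)$ is bounded in terms of $c$. So it suffices to
find $c$ such that $\Av^d(\delta_b)=0$ whenever a simple root $\alpha$ has degree $>c$.

Let $P$ be the maximal parabolic whose radical contains $\alpha$. The group $G(\cO_N)$
acts on $\Bun$ and commutes with $\Av^d$. We may therefore assume that the level
structure is compatible with the $P$-reduction, and obtain a point $b_P$.

Filter the unipotent radical of $P$ with quotients $\mathfrak u^i$ that are
representations of $M$. The bundles $\mathfrak u^i_{b_M}$ are extensions of line
bundles whose degrees tend to infinity with $c$. The modifications $b'_M$ of $b_M$ that
arise in Sect. \ref{parabolic} have poles bounded in terms of $d$ and $V$. Hence
$H^1(X,\mathfrak u^i_{b'_M}(-N))=0$ for all of them, once $c$ is large.

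The fiber of $\mathfrak q$ over such $b'_M$ is the classifying stack of a connected
unipotent group. Thus $\mathfrak q_!\G^\theta=0$ implies $\G^\theta=0$.
\end{proof}

\ssec{Proof of Theorem \ref{main} in a special case}\label{special}

Assume that $N\neq0$ and that $S$ contains points $y_1,y_2$ as in Theorem \ref{Euler}.
Then $U$ is affine. Let $d>d_0$. We argue by induction on the semisimple rank of $G$.
The hypotheses and the number $d_0$ pass unchanged to Levi subgroups, so
Lemma \ref{bounded} applies.

Suppose that $\Av^d\neq0$. Among the points $b$ with $\Av^d(\delta_b)\neq0$, choose one
with $\dim\Aut(b)$ maximal. Let $\iota:\on{pt}/\Aut(b)\to\Bun$ be the embedding. We saw
in the proof of Proposition \ref{affine} that $\Aut(b)$ is unipotent. Hence $\delta_b$
is a shift of $\iota_!\G$ for a perverse sheaf $\G$.

All other points in the closure of $b$ have automorphism groups of larger dimension. By
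Lemma \ref{kernel}, $\Av^d$ kills the cone of $\iota_!\G\to\iota_*\G$. Thus
$$\Av^d(\iota_!\G)\simeq\Av^d(\iota_*\G).$$
The left side lies in $\D^{\geq0}$ by Proposition \ref{affine}. The right side lies in
$\D^{\leq0}$ by the same proposition and Theorem \ref{right exact}. So this object is
perverse, and by Theorem \ref{Euler} its stalks have Euler characteristic zero. But a
non-zero perverse sheaf is a shifted non-zero local system on an open part of its
support. Hence $\Av^d(\delta_b)=0$, a contradiction.

\ssec{The general case}

Choose distinct $y_1,y_2\in U$. The special case applies to $U-\{y_1,y_2\}$ and the
level $N+y_2$, for which the bound \eqref{bound} equals $d_0+2mn$. Pull-back along
$\Bun_{G,N+y_2}\to\Bun_{G,N}$ is conservative and commutes with averaging over
$U-\{y_1,y_2\}$. So the same vanishing holds at level $N$. Two applications of the
next lemma complete the proof of Theorem \ref{main}.

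\begin{lem}
Let $E$ be disjoint from $V$, and let $x\in U$. If the averaging functors of
$E|_{U-x}$ vanish for all $d>d_0+mn$, then those of $E$ vanish for all $d>d_0$.
\end{lem}

\begin{proof}
Fix $b$. We first check that $\He_{W,x}\Av^d(\delta_b)\in\D^{\geq0}$ for all $W$ and
$d$. For affine $U$ this is Proposition \ref{affine}.

Let $U=X$. Verdier duality sends $W_x$ to $W^\dagger_x$, where $W^\dagger$ is the dual
of $W$ twisted by a fixed automorphism of $\cG$. By Lemma \ref{Laumon}(4) and
properness, the dual of our object is
$\He_{W^\dagger,x}\Av^d_{E^*,V^\dagger}(b_*\Lambda)$. Since $E^*$ is disjoint from
$V^\dagger$, this lies in $\D^{\leq0}$ by Theorem \ref{right exact}.

Now let $d>d_0$, $r=mn$ and $e=d+r$. Let $j:(U-x)^{(e)}\to U^{(e)}$ be the embedding.
There is an exact sequence in $\Sph(U^{(e)})^\heartsuit$
$$0\to j_!j^*\cL^e\to\cL^e\to(\wedge^1\bV_x)_x\star\cL^{e-1}\to\dots\to
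(\wedge^r\bV_x)_x\star\cL^{d}\to0,$$
where $(\wedge^i\bV_x)_x$ is placed over the divisor $ix$. To define the differential,
restrict $\cL^a$ to the divisors containing $x$. Map it to $(\bV_x)_x\star\cL^{a-1}$ by
the inclusion of $\Sigma_a$-invariants into $\Sigma_{a-1}$-invariants, and apply the
wedge product. At a divisor containing $x$ with multiplicity $a>0$, exactness is that of
the dual Koszul complex, with terms $\wedge^i\bV_x\otimes\Gamma^{a-i}\bV_x$.

By hypothesis $j_!j^*\cL^e\star\delta_b=0$. Hence
$\He_{\wedge^r\bV_x,x}\Av^d(\delta_b)$ is an iterated extension of the objects
$$\He_{\wedge^i\bV_x,x}\Av^{d+r-i}(\delta_b)[-1],\qquad0\leq i<r.$$
The representation $\wedge^r\bV_x$ is invertible. Therefore, if all
$\He_{W,x}\Av^d(\delta_b)$ with $d>d_0$ lie in $\D^{\geq c}$, they all lie in
$\D^{\geq c+1}$. Starting from $c=0$, we find that they vanish.
\end{proof}

\section{The Tannakian argument}\label{Tannakian}

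\ssec{}\label{properties}

Fix $y\in U$. In Sect. \ref{quotient} we construct a Serre subcategory
$\Pd\subset\Pv(\Bun)$ with two properties.

\smallskip
\noindent\emph{Property 1.} Let $\cP\in\Pv(\Bun)$ and $W\in\Rep(\cG)$. Then
$h^i(\He_{W,y}\cP)\in\Pd$ for $i\neq0$. If $\cP\in\Pd$, the same holds for $i=0$.

\smallskip
\noindent\emph{Property 2.} If $\cF$ is Hecke-connective and $\cP\in\Pd$, then
$\Hom(\cF,\cP)=0$.

\smallskip
Granting this, we prove Theorem \ref{right exact}, first for $d=1$. Short exact
sequences in $E$ give exact triangles of functors $\Av^1$, so we may assume for now
that $E$ is irreducible. Since $\Av^1$ commutes with the $\He_{W,x}$, it suffices to
show that $\Av^1(\cF)\in\D^{\leq0}$ for Hecke-connective $\cF$.

\ssec{}

Let $\Pv_U$ be the category of complexes on $U\times\Bun$ that are ULA over $U$ and have
perverse fibers. After a shift by $1$, it is a full subcategory of $\Pv(U\times\Bun)$
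closed under subquotients. It contains the relative perverse cohomology sheaves of every
ULA complex. For these facts see \cite[\S1]{HS}. We write $\cF_U$ for the pull-back of
$\cF\in\D(\Bun)$ to $U\times\Bun$.

Let $\Pt=\Pv(\Bun)/\Pd$. Let $\Pt_U$ be the quotient of $\Pv_U$ by the objects whose
fiber at $y$ lies in $\Pd$. The fiber functor $\cX\mapsto\cX_y$ from $\Pt_U$ to $\Pt$
is exact and faithful.

Let $\bH_W$ be the endofunctor of $\D(U\times\Bun)$ given by convolution with $\cS_W$
over $U$. On the fiber over $x$ it is $\He_{W,x}$. By fusion, the functors $\bH_W$ and
$\He_{W',y}$ define an action of $\Rep(\cG\times\cG)$, which on the fiber at $y$
factors through restriction to the diagonal. These functors preserve the ULA property,
being twisted products followed by proper direct images. By Property 1 they induce
actions by exact functors on $\Pt_U$ and $\Pt$. These actions are also exact in the
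representation.

\begin{lem}\label{stable}
Let $L$ be a local system on $U$ that is semisimple or has finite monodromy, and let
$\cP\in\Pv(\Bun)$. For any subobject $\cX\subset L\otimes\cP_U$, the subobject
$\cX_y\subset L_y\otimes\cP$ is stable under $\pi_1(U,y)$.
\end{lem}

\begin{proof}
If $L$ is irreducible, all subobjects have the form $L\otimes\cP'_U$ with
$\cP'\subset\cP$. The semisimple case follows by taking isotypic components. If the
monodromy is finite, pass to a connected Galois cover trivializing $L$. There $\cX$ is a
subobject of a pull-back from $\Bun$, hence is itself a pull-back \cite[4.2.6]{BBD}.
So its fibers at all points above $y$ coincide.
\end{proof}

The lemma passes to the quotient categories, and then to their ind-completions.

\ssec{}

Let $\cF$ be Hecke-connective and put $\cX=E\otimes\bH_V(\cF_U)$. This complex is ULA
over $U$, with fibers in $\D^{\leq0}$. We have $\Av^1(\cF)=\on{pr}_!\cX[1]$, where
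$\on{pr}$ is the projection to $\Bun$. Hence $\Av^1(\cF)\in\D^{\leq1}$. Applying this to
the Hecke translates of $\cF$, we see that $\Av^1(\cF)[1]$ is Hecke-connective.

Suppose that $\cP'=h^1(\Av^1(\cF))$ is non-zero. We will show that $E$ occurs in $V$.
The truncation map $\Av^1(\cF)[1]\to\cP'$ is non-zero, so $\cP'\notin\Pd$ by Property 2.

By adjunction, $\Hom(\cP',\cP'')=\Hom(\cX,\cP''_U)$ for all perverse $\cP''$. Every
quotient of $\cP'_U$ is a pull-back. It follows that the $0$-th relative cohomology of
$\cX$ surjects onto $\cP'_U$. Putting $\cP=h^0(\cF)$, we obtain a surjection in $\Pt_U$
\begin{equation}\label{surjection}
E\otimes\bH_V(\cP_U)\twoheadrightarrow\cP'_U,\qquad\cP'\neq0\text{ in }\Pt.
\end{equation}

\ssec{}

We now pass to Hecke eigen-objects at the single point $y$, in the manner of \cite{AG}.
The regular representation $\cO_{\cG}$ is a commutative algebra in
$\on{Ind}\Rep(\cG)$. Let $\cB$ and $\cB_U$ be the categories of $\cO_{\cG}$-modules in
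$\on{Ind}\Pt$ and $\on{Ind}\Pt_U$, for the action by the functors $\He_{W',y}$. They are
Grothendieck abelian categories. The functors $\bH_W$ act on $\cB_U$, and the fiber
functor $\cB_U\to\cB$ is exact and faithful.

Let $\underline W$ be the vector space underlying $W$. The isomorphism
$W\otimes\cO_{\cG}\simeq\underline W\otimes\cO_{\cG}$ gives, for $\cQ\in\cB$,
$$\bH_W(\cQ_U)_y=\He_{W,y}(\cQ)\simeq\underline W\otimes\cQ.$$
This is functorial in $\cQ$ and $W$, and compatible with tensor products.

The module $\cO_{\cG}\star\cP'$ contains $\cP'$, so it is non-zero. It is finitely
generated, because $\cP'$ is compact in $\on{Ind}\Pt$. By Zorn's lemma it has a simple
quotient $\cQ\in\cB$. From \eqref{surjection} we get a non-zero map
$$E\otimes\bH_V\bigl((\cO_{\cG}\star\cP)_U\bigr)\to\cQ_U.$$
Its fiber at $y$ amounts to a map $\cO_{\cG}\star\cP\to\bV_y^*\otimes\cQ$, whose image
is isomorphic to some $\cQ^{\oplus a}$. Since the fiber functor is faithful, the
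displayed map factors through $E\otimes\bH_V(\cQ_U^{\oplus a})$. Consequently
$$\Hom_{\cB_U}(E\otimes\bH_V(\cQ_U),\cQ_U)\neq0.$$

Let $\mathsf D$ be the division algebra $\on{End}(\cQ)$, and $C$ its center. The fiber
functor embeds the last $\Hom$ space into $\bV_y^*\otimes\mathsf D$ as a
$\mathsf D$-sub-bimodule. Choose in it a non-zero element with the fewest non-zero
coordinates, and scale one coordinate to $1$. Its commutator with any element of
$\mathsf D$ has fewer non-zero coordinates, and so vanishes. We have found a map
$$\phi:E\otimes\bH_V(\cQ_U)\to\cQ_U\quad\text{with}\quad0\neq\phi_y\in\bV_y^*\otimes C.$$

\begin{prop}\label{orbit}
The $\cG(\ol C)$-orbit of $\phi_y$ in $\bV_y^*\otimes\ol C$ is stable under $\pi_1(U,y)$.
\end{prop}

\begin{proof}
Let $f\in\bigoplus_{i\leq r}\bV_y^{\otimes i}\otimes C$ define a polynomial function
that vanishes on the orbit. Let $W$ be the finite-dimensional representation of $\cG$
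over $\Lambda$ generated by $f$. All elements of $W$ vanish at $\phi_y$. Put
$$L=\bigoplus_{i\leq r}E^{\otimes i}\otimes\Hom_{\cG}(W,V^{\otimes i}).$$
This local system is semisimple if $\Lambda=\Ql$, and has finite monodromy if
$\Lambda=\Fl$. The space $L_y\otimes C$ consists of the $\cG$-maps from $W$ to
$\bigoplus_i\bV_y^{\otimes i}\otimes C$. Let $\alpha\in L_y\otimes C$ be the inclusion.

Iterating $\phi$ gives maps $E^{\otimes i}\otimes\bH_{V^{\otimes i}}(\cQ_U)\to\cQ_U$
with fibers $\phi_y^{\otimes i}$. Together they define a map
$L\otimes\bH_W(\cQ_U)\to\cQ_U$, and by adjunction a map
$$\psi:L\otimes\cQ_U\to\bH_{W^*}(\cQ_U).$$
An element $\alpha'\in L_y\otimes C$ is a map $\cQ\to L_y\otimes\cQ$. Its composition
with $\psi_y$ is the element $w\mapsto\alpha'(w)(\phi_y)$ of $W^*\otimes C$.

Thus $\alpha$ maps $\cQ$ into $(\ker\psi)_y$. By Lemma \ref{stable}, so does
$\gamma\alpha$ for every $\gamma\in\pi_1(U,y)$. This gives $(\gamma f)(\phi_y)=0$.
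Hence every $\gamma\phi_y$ lies in the closure of the orbit. Since $\pi_1(U,y)$ commutes
with $\cG$, it preserves this closure, and therefore also the open orbit in it.
\end{proof}

\ssec{}

Let $\ol\Pi$ be the Zariski closure of the monodromy group. The non-zero
$\varphi\in\bV_y^*$ with $\ol\Pi\varphi\subset\cG\varphi$ form a constructible set
defined over $\Lambda$. It has a $\ol C$-point by Proposition \ref{orbit}, hence it has
a $\Lambda$-point $\varphi$.

View $\varphi$ as a map $V\to E_y^*$. For each $\gamma$ there is $g\in\cG(\Lambda)$ with
$\gamma\circ\varphi=\varphi\circ g$. So the image of $\varphi$ is stable under
monodromy, and $\varphi$ is surjective. Moreover $g$ preserves $\ker\varphi$.
Lemma \ref{monodromy}, applied to the stabilizer of $\ker\varphi$, shows that $E$ occurs
in $V$. This contradiction proves Theorem \ref{right exact} for $d=1$.

\ssec{The case $d>1$}

If $\ell\leq d$, the functor $\Av^d$ need not be a summand of $(\Av^1)^d$. We use the
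bar complex, which plays the role of the Koszul complexes of \cite{Ga2}. Let $\cF$ be
Hecke-connective. We argue by induction on $d$, and again it suffices to show
$\Av^d(\cF)\in\D^{\leq0}$.

If $\cT\in\Sph(Z)$ has fibers in degrees $\leq c$, then so does $\He(\cT,\cF)$. Hence
\begin{equation}\label{estimate}
\cT\star\cF\in\D^{\leq c+2\dim Z}.
\end{equation}

By Lemma \ref{Laumon}(2), transfer from $\Sigma_a\times\Sigma_{a'}$ to $\Sigma_{a+a'}$
defines an associative product $\cL^a\star\cL^{a'}\to\cL^{a+a'}$. Let $\cC$ be the part
of weight $d$ of the reduced bar complex. Its term in degree $-s$, for $1\leq s\leq d$, is
$$\bigoplus_{a_1+\dots+a_s=d,\ a_i>0}\cL^{a_1}\star\dots\star\cL^{a_s}.$$
Its fiber at $\sum_{i=1}^rd_ix_i$ is the part of multidegree $(d_i)$ of the bar complex
of the divided power algebra $\bigotimes_i\Gamma(\bV_{x_i})$. By the K\"unneth formula
its homology is
$$\bigotimes_{i=1}^r\on{Tor}^{\Gamma(\bV_{x_i})}_\bullet(\Lambda,\Lambda)_{d_i}.$$
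Since all $d_i>0$, this lies in cohomological degrees $\leq-r$. By \eqref{estimate}, the
strata of $U^{(d)}$ with $r<d$ contribute to $\cC\star\cF$ only in degrees $\leq d-1$.

Let $j$ be the embedding of the stratum $r=d$. There $\cC$ is isomorphic to $\cT[d]$,
where $\cT$ is the image of the antisymmetrizer on $j^*\cA^d$. By \eqref{estimate},
$j_!\cT\star\cF$ lies in $\D^{\leq2d}$, and its $h^{2d}$ is a quotient of
$$h^{2d}(j_!j^*\cA^d\star\cF)=h^{2d}(\cA^d\star\cF)=h^d\bigl((\Av^1)^d(\cF)\bigr)=0.$$
We conclude that $\cC\star\cF\in\D^{\leq d-1}$.

By induction, the term of $\cC$ with $s\geq2$ factors contributes in degrees
$\leq d-s\leq d-2$. The remaining term is $\cL^d[1]$. Hence
$\cL^d[1]\star\cF\in\D^{\leq d-1}$, that is, $\Av^d(\cF)\in\D^{\leq0}$.

\section{Construction of the quotient}\label{quotient}

\ssec{}

Let $K$ be the local field at $y$, and $\Gr$ the affine Grassmannian at $y$. We use the
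main theorem of \cite{BGMRR} in the following form. There is a subgroup $J\subset G(K)$,
conjugate under $G_{ad}(K)$ to the pro-unipotent radical of an Iwahori subgroup. There
are also a character $\chi:J\to\mathbb G_a$ and a $(J,\chi)$-equivariant perverse sheaf
$\Delta$ on $\Gr$, with this property:

\smallskip
\noindent\emph{The functor $W\mapsto\Delta\star W_y$ takes values in perverse sheaves
and is exact and faithful. It sends Weyl modules to $!$-extensions, and dual Weyl
modules to $*$-extensions, of shifted rank one local systems on $J$-orbits.}

\smallskip
In \cite{BGMRR} this is proved under an assumption satisfied by adjoint groups. We have
translated the minimal Whittaker orbit to the base point. The statement for $G$ follows
from that for $G_{ad}$, since the components of $\Gr$ map by universal homeomorphisms
onto components of the Grassmannian of $G_{ad}$, compatibly with convolution.

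A representation is \emph{tilting} if it has both a Weyl and a dual Weyl filtration.
Tensor products of tilting modules are tilting \cite[II.E]{Ja}. For each $W$ there is a
tilting $\sT\neq0$ such that $\sT\otimes W$ is tilting. This is trivial in
characteristic $0$. In characteristic $\ell$, take $\sT=\on{St}_r\otimes\on{St}_r$,
where $\on{St}_r$ is the $r$-th Steinberg module of a cover of $\cG$. Indeed,
$\on{St}_r\otimes W$ is induced from $(\ell^r-1)\rho\otimes W$, whose weights are
dominant for large $r$. By Kempf's theorem it has a dual Weyl filtration, and the same
applies to its dual.

\ssec{}

Let $\Bun^\infty$ classify points of $\Bun$ together with a trivialization on the formal
disc at $y$. The group $G(K)$ acts on it. Put $J'=\ker\chi$ and
$\Bun'=\Bun^\infty/J'$, and consider the correspondence
$$\Bun'\overset{a}\longleftarrow\Bun^\infty\times^{J'}\Gr\overset{c}\longrightarrow\Bun.$$
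A $J'$-equivariant complex $\cW$ on $\Gr$ defines a functor
$$\cF\mapsto\cW\star\cF=a_!(\cW\otimes c^*\cF)[\dim\Bun'-\dim\Bun].$$
Let $\Phi_W$ be this functor for $\cW=\Delta\star W_y$. Then
$\Phi_W\circ\He_{W',y}=\Phi_{W\otimes W'}$.

\begin{lem}\label{Phi}
{\em(1)} If $\sT$ is tilting, then $\Phi_\sT$ is t-exact.

\noindent{\em(2)} If $\Phi_\sT(\cF)=0$, then $\Phi_\sT(\He_{W,y}\cF)=0$ for all $W$.
\end{lem}

\begin{proof}
Let $O\subset\Gr$ be a $J$-orbit. It is an affine space. On
$\Bun^\infty\times^{J'}O$, the map $a$ is affine, and $c$ is smooth of relative
dimension $\dim\Bun'-\dim\Bun+\dim O$. So the $!$-extension of a perverse local system
on $O$ acts by a left exact functor. Since $a$ is ind-proper, the $*$-extension acts by
a right exact one. The sheaf $\Delta\star\sT_y$ has filtrations of both kinds, which
proves (1).

For (2), apply $\Phi_\sT$ to $\bH_W(\cF_U)$. The result is ULA over $U$. It vanishes
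over $U-y$, where the two functors commute. Hence it also vanishes over $y$.
\end{proof}

\ssec{}

Define $\Pd$ to consist of the perverse sheaves killed by $\Phi_\sT$ for some tilting
$\sT\neq0$. By Lemma \ref{Phi}, $\ker\Phi_\sT\subset\ker\Phi_{\sT\otimes\sT'}$. Thus
$\Pd$ is a directed union of Serre subcategories, and is itself one.

\ssec{Verification of Property 1}

Choose a tilting $\sT\neq0$ with $\sT\otimes W$ tilting. Both $\Phi_\sT$ and
$\Phi_\sT\circ\He_{W,y}$ are exact, so $\Phi_\sT$ kills $h^i(\He_{W,y}\cP)$ for
$i\neq0$. The second assertion follows from Lemma \ref{Phi}.

\ssec{Verification of Property 2}

Let $\Phi_\sT(\cP)=0$ and put $\cW=\Delta\star\sT_y$. Consider the functor
$\cT\mapsto\cW\star\cT$ from $\Sph(y)$ to $J'$-equivariant complexes on $\Gr$. Its right
adjoint is $*$-convolution with $\cW^\vee$, the Verdier dual of $\cW$ transported by
inversion and suitably shifted. Let $\cR=\cW^\vee\star\cW\in\Sph(y)$. By associativity,
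$\cR\star\cP=\cW^\vee\star\Phi_\sT(\cP)=0$.

For perverse $\cT\in\Sph(y)$ and $i>0$ we have
$$\Hom(\cT[i],\cR)=\Hom(\cW\star\cT[i],\cW)=0,$$
since $\cW\star\cT$ and $\cW$ are perverse. So $\cR\in\D^{\geq0}$. The unit map
$\mathbf 1_y\to\cR$ corresponds to the identity of $\cW\neq0$, and hence is non-zero. As
$\mathbf 1_y$ is simple, it embeds into $h^0(\cR)$. Therefore the fiber $\cI$ of
$\mathbf 1_y\to\cR$ lies in $\D^{\geq1}$.

Now $\cP\simeq\cI\star\cP$ is an iterated extension of objects $\He_{W,y}(\cP)[-i]$ with
$i\geq1$. For Hecke-connective $\cF$,
$$\Hom(\cF,\He_{W,y}(\cP)[-i])=\Hom(\He_{W^*,y}(\cF),\cP[-i])=0.$$
This proves Property 2 and completes the proof of Theorem \ref{right exact}.

\section{Euler characteristics}\label{sect Euler}

\ssec{}

We now prove Theorem \ref{Euler}. Passing to the reductions of lattices changes neither
the slopes of $E$ nor the Euler characteristics of the stalks of $\cK^d$. So we may
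assume that $\Lambda=\Fl$, and that $V$ is the reduction of a $\Ql$-representation
$\wt V$. Let $P_x\subset I_x$ denote the wild inertia and inertia groups at $x$.

\begin{lem}\label{wild}
The Euler characteristic of $\cK^d(b',b)$ depends on $E$ only through its rank and its
restrictions to the groups $P_x$, $x\in S$.
\end{lem}

\begin{proof}
We use Deligne's formula \cite[\S2]{Il}. Let $\wt Y\to Y$ be a torsor under a finite
group $H$, and let $L$ be the $\Fl$-local system on $Y$ given by a representation of
$H$. Fix a normal equivariant compactification of $\wt Y$. Then $\chi_c(Y,L)$ depends
only on the Brauer traces on $L$ of those $h\in H$ that have $p$-power order and fix a
point of the compactification.

Let $E$ and $E'$ have the same rank and isomorphic restrictions to each $P_x$. Let
$\wt U\to U$ be a Galois cover with group $\Pi$ trivializing both, and $\wt X$ its
compactification. Stratify the scheme of modifications between $b$ and $b'$ by normal
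strata $Y$, on each of which the multiplicities $d_1,\dots,d_r$ of the divisor and the
relative positions at its $r$ points are constant.

Orderings of the $r$ points compatible with these data, together with lifts of the
points to $\wt U$, form a torsor $\wt Y\to Y$ under a subgroup
$H\subset\Pi^r\rtimes\Sigma_r$. By Lemma \ref{Laumon}(1), the cohomology sheaves of
$\cL^d$ on $Y$ come from representations of $H$. Choose the compactification of $\wt Y$
so that it maps to $\wt X^r$.

The action of $h=((\gamma_i),\tau)$ on these representations is obtained functorially
from $r$ copies of the fiber of $E$, with the maps $\gamma_i$ from the $i$-th copy to
the $\tau(i)$-th. Up to isomorphism, this system is determined by the actions of the
products of the $\gamma_i$ along the cycles of $\tau$.

Suppose $h$ has $p$-power order and fixes a point of $\wt X^r$. Then each such product
has $p$-power order and fixes a point of $\wt X$, so it lies in a wild inertia group.
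The systems for $E$ and $E'$ are therefore isomorphic, and the Brauer traces agree.
\end{proof}

\ssec{}\label{automorphic}

Let $X$ be defined over $\Fq$, with function field $F$ and ad\`eles $\bA$. Take the
split form of $G$ over $\Fq$, and identify $\Ql$ with $\mathbb C$. We use four results.

\smallskip
\noindent(a) Let an element of the Hecke algebra of $G(\bA)$ kill all representations
parabolically induced from cuspidal automorphic representations of Levi subgroups,
including $G$ itself. Then it kills $C_c^\infty(G(F)\backslash G(\bA))$. This follows
from the density of pseudo-Eisenstein series \cite[II.1]{MW}.

\smallskip
\noindent(b) For each inertial class of representations of $GL_m(F_x)$ there is a
representation $\tau_x$ of an open subgroup $J_x\subset GL_m(\cO_x)$ such that every
irreducible representation containing $\tau_x$ lies in this class \cite{BK}.

\smallskip
\noindent(c) A cuspidal automorphic representation of $GL_m$ corresponds to a Weil local
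system, compatibly with the local Langlands correspondence at all places \cite{LL}.

\smallskip
\noindent(d) A cuspidal automorphic representation of level $N$ of a split group $M$
has a parameter $\sigma$ from the Weil group of $X-N$ to $\check M(\Ql)$, compatible
with its Satake parameters \cite{VL}. Its slopes at a point $x$ of $N$ are at most
$N_x-1$ in every representation of $\check M$. We prove this last bound in the Appendix.

\smallskip
In (c) and (d), an arbitrary central character is reduced to one of finite order by a
twist that factors through the degree.

\begin{lem}\label{globalization}
For large $q$ there is a Weil $\Ql$-local system $\wt E$ of rank $m$ on $U$ with two
properties. Its reduction is isomorphic to $E$ on each $P_x$. The group $I_{y_1}$ has no
trivial composition factor in $\wt E$.
\end{lem}

\begin{proof}
Let $x\in S-\{y_1,y_2\}$. The representation $E|_{P_x}$ lifts uniquely to
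characteristic $0$. The group $I_x$ acts on $E$ through an extension of a cyclic group
by the image of $P_x$, and it preserves the isomorphism class of the lift. As the
quotient is cyclic, the lift extends to a representation $\rho_x$ of $I_x$ with finite
image. Let $\rho_{y_1}$ be the sum of $m$ copies of a non-trivial tame character of
finite order.

For large $q$ the points of $S$ are rational and each $\rho_x$ extends to the local Weil
group. It then determines an inertial class for $GL_m(F_x)$. Let $(J_x,\tau_x)$ be as in
(b). At $y_2$ take the first congruence subgroup, and at the places $v$ of $U$ take
$GL_m(\cO_v)$, each with the trivial representation.

The product $J$ of these groups meets $GL_m(F)$ trivially: an element of the
intersection is constant and equals $1$ at $y_2$. So $\bigotimes\tau_x$ occurs in
$C_c^\infty(GL_m(F)\backslash GL_m(\bA))$. By (a), applied to the corresponding
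idempotent, it occurs in a representation induced from cuspidal representations $\pi_i$.

Let $\wt E$ be the sum of the local systems attached to the $\pi_i$ by (c). It is lisse
on $U$. It is tame at $y_2$, where the $\pi_i$ have depth zero. At the other points of
$S$, its restriction to $I_x$ has semisimplification $\rho_x$.
\end{proof}

\ssec{Proof of Theorem \ref{Euler}}

By Lemma \ref{wild} we may replace $(E,V)$ by $(\wt E,\wt V)$. Fix $b$ and $b'$. Let
$\Fq$ be any finite field over which $b$, $b'$, $\wt E$ and the points of $S$ are
defined. It suffices to show that Frobenius has trace zero on $\cK^d(b',b)$. Indeed, the
same then holds for all its positive powers, so the Euler characteristic is zero.

Normalize the Satake sheaves by the usual half-integral Tate twists. The trace function
of $\cL^d$ defines an element $h_d$ of the spherical Hecke algebra of the places of $U$.
The trace in question is a multiple of a matrix entry of $h_d$ on finitely supported
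functions on $\Bun(\Fq)$. We may correct $h_d$ by a sign on each connected component of
the Grassmannian. Then Lemma \ref{Laumon}(3), for a Borel subgroup, shows that its Satake
transform at a parameter $\sigma$ is the coefficient of $z^d$ in
$$L(U,\wt E\otimes\wt V_\sigma,z).$$

By (a), it is enough to show that $h_d$ kills the vectors of level $N$ in each
representation induced from a cuspidal $\pi$. If such vectors exist, then $\pi$ has
level $N$, by the Iwasawa decomposition. On them $h_d$ acts by the above coefficient,
with $\sigma$ given by (d).

Since $U$ is affine, $H^0_c(U,\wt E\otimes\wt V_\sigma)=0$. Since $\sigma$ is unramified
at $y_1$, the sheaf $\wt E\otimes\wt V_\sigma$ has no $I_{y_1}$-coinvariants, so
$H^2_c=0$. By the Grothendieck--Ogg--Shafarevich formula, the $L$-function is a
polynomial of degree
$$mn(2g-2+|S|)+\sum_{x\in S}\on{Swan}_x(\wt E\otimes\wt V_\sigma).$$
The tensor product of representations of slopes $s$ and $s'$ has slopes
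$\leq\max(s,s')$. By (d), the degree is therefore at most $d_0$. So the coefficient of
$z^d$ vanishes for $d>d_0$.

\section{Optimality of the bound}\label{sect optimal}

\ssec{}

We prove Theorem \ref{optimal}, first for a maximal torus $T\subset G$. We look for a
$\check T$-local system $\sigma$ on $X-N$, of conductor $\leq N$, with
$-\chi_c(U,E\otimes V_\sigma)=d_0$. If $N$ is reduced, the trivial one will do.

Otherwise, let $x$ be a point with $N_x\geq2$. The characters of
$I_x^{N_x-1}/I_x^{(N_x-1)+}$ form a group isomorphic to $k$. Each extends to a character
of $I_x$ of $p$-power order. Any collection of such local characters comes from a
character of $\pi_1(X-N)$, since $H^2(X,\mathbb Z/p^r)=0$.

We can thus prescribe the restriction of $\sigma$ to $I_x^{N_x-1}$ to be any
homomorphism $\xi_x$ from the weight lattice to $k$. No weight $\mu$ of $V$ is divisible
by $p$. So for general $\xi_x$, each $\xi_x(\mu)$ is non-trivial and is not inverse to a
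character occurring in $E$. Then $E\otimes\mu(\sigma)$ has slopes
$\max(s_{x,i},N_x-1)$, as required.

By geometric class field theory, $\sigma$ is the eigenvalue of a rank one local system
on $\Bun_{T,N}$. The averaging functor tensors it with
$R\Gamma_c(U^{(d)},(E\otimes V_\sigma)^{(d)})[d]$. By the symmetric K\"unneth formula
\cite[XVII, 5.5.21]{SGA4}, this complex has Euler characteristic $\binom{d_0}{d}$. So
the functor for $T$ is non-zero when $0\leq d\leq d_0$. It commutes with translations,
so by Lemma \ref{kernel} it is non-zero on every $\delta_{b_T}$.

\ssec{}

Choose $b_T$ for which all simple roots have very large degree. Apply
Sect. \ref{parabolic} to a Borel subgroup $B$ and the induced $B$-bundle. By the above,
some $\G^\theta$ is non-zero.

The $B$-bundles at which the $\G^\theta$ have non-zero stalks still have strictly
dominant degree, and a $G$-bundle has at most one reduction of that kind. Hence the
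objects $\mathfrak p_!\G^\theta$ have the same non-zero stalks as the $\G^\theta$, at
pairwise disjoint sets of points. It follows that $\Av^d_{E,V}(\delta_b)\neq0$.

\section*{Appendix}

\ssec*{A.1}

We prove the bound used in Sect. \ref{automorphic}(d). Let $G$ be split over $\Fq$, let
$x\in X(\Fq)$, and let $\nu=N_x\geq1$. Let $\sigma$ be a parameter occurring in
V.~Lafforgue's decomposition of cusp forms of level $N$, invariant under a lattice $\Xi$
in the center.

\medskip
\noindent{\bf Proposition A.2.} {\it For every $\Ql$-representation $V$ of $\cG$, the
group $I_x^{(\nu-1)+}$ acts trivially on $V_\sigma$.}

\medskip
For $GL_n$ this follows from \cite{LL}, since the local correspondence preserves depth.
The argument below is based on the geometric description of the ramification filtration
by Abbes and Saito \cite{AS}.

\ssec*{A.3}

We recall what is needed from \cite{VL}. Put $\cS=\cS_{V^*\boxtimes V}$. Let
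$\mathcal M$ be the degree $0$ compactly supported cohomology, with coefficients in
$\cS$, of the stack of shtukas with two legs modulo $\Xi$. It is an ind-sheaf on
$(X-N)^2$. The map $\mathbf 1\to V^*\otimes V$ attaches to each finitely supported
function $h$ on $\Bun(\Fq)/\Xi$ a section $c(h)$ of $\mathcal M$ along the diagonal.

For cuspidal $h$, specialize $c(h)$ to a geometric generic point of $X^2$. It lands in a
subspace on which the geometric Galois group of $X^2$ acts through a continuous action
of $\on{Gal}(\ol F/F)^2$. Acting by $(1,\gamma)$, returning to the diagonal and applying
$V^*\otimes V\to\mathbf 1$ defines the excursion operator $S_\gamma$. It does not depend
on the specialization arrow, and $S_1=\dim V$. On the summand indexed by $\sigma$, its
only eigenvalue is $\on{tr}(\sigma(\gamma),V)$.

Choose a Hecke eigenform $h\neq0$ in that summand. Enlarge $N$ away from $x$, so that
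the points in the support of $h$ have trivial automorphism group schemes. This does not
change the semisimple representation $V_\sigma$, by Chebotarev's theorem.

Let $k=\ol{\mathbb F}_q$, and let $t$ be an \'etale coordinate on $X$ centered at $x$.
Put
$$Z=\on{Spec}k[[t_1,a]],\qquad t_2=t_1+at_1^\nu,\qquad Z^\circ=Z-\{t_1=0\}.$$
The functions $t_1,t_2$ define maps $x_1,x_2:Z\to X$, and hence a map
$Z^\circ\to(X-N)^2$. The preimage of the diagonal is $\{a=0\}$. We will prove:

\smallskip
\noindent(i) The image of $\pi_1(Z^\circ)$ in $I_x\times I_x$ contains
$1\times I_x^{(\nu-1)+}$.

\smallskip
\noindent(ii) The section $c(h)$ extends from $\{a=0\}$ to a section of $\mathcal M$
over $Z^\circ$.

\smallskip
Together these give $S_\gamma h=S_1h$ for $\gamma\in I_x^{(\nu-1)+}$. Hence
$\on{tr}(\sigma(\gamma),V)=\dim V$. Since $\sigma(\gamma)$ has finite order, it acts
trivially on $V$, which is the proposition.

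\ssec*{A.4. Proof of (i)}

Let $k((u))$ be a finite Galois extension of $k((t))$ with group $\Pi$, and write
$t=f(u)$. For $\tau\in\Pi$ put $i(\tau)=v_u(\tau u-u)$. Let
$1\neq\gamma\in\Pi^{(\nu-1)+}$, and put $u_s=u+s(\gamma u-u)\in k[s][[u]]$. Up to a
unit, $f(u_s)-f(u)$ equals $\prod_\tau(u_s-\tau u)$. Its valuation is thus at least
$$\sum_{\tau\in\Pi}\min(i(\gamma),i(\tau))
=|\Pi|\cdot\bigl(\varphi(i(\gamma)-1)+1\bigr)>\nu\,|\Pi|,$$
where $\varphi$ is the Herbrand function \cite[IV, \S3]{Se}.

So $t_1=f(u)$ and $a=(f(u_s)-f(u))/f(u)^\nu$ define a map
$\on{Spec}k[s][[u]][u^{-1}]\to Z^\circ$. The pair $(u,u_s)$ lifts it to the
$\Pi\times\Pi$-cover of $Z^\circ$. At $s=0$ and $s=1$ we obtain the points $(u,u)$ and
$(u,\gamma u)$, which therefore lie in the same connected component. Hence $(1,\gamma)$
lies in the image of $\pi_1(Z^\circ)$. Base points are immaterial, as
$1\times\Pi^{(\nu-1)+}$ is a normal subgroup.

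\ssec*{A.5. Proof of (ii)}

By linearity we may replace $h$ by the characteristic function of one point $b$ without
automorphisms. We construct a chart of the stack of shtukas over $Z^\circ$ that extends
over $Z$.

Consider the Beilinson--Drinfeld Grassmannian of the projective line with coordinate
$w$, with legs at $w=0$ and $w=a$. Its open cell consists of the maps
$g:\mathbb P^1-\{0,a\}\to G$ with $g(\infty)=1$. Let $C\to Z$ be the part of this cell
lying in the support of $\cS$. We substitute $w=(t-t_1)/t_1^\nu$. Since
$$\frac1w=\frac{t_1^\nu}{t-t_1},\qquad\frac1{w-a}=\frac{t_1^\nu}{t-t_2},$$
a point $g$ of $C$ becomes a $G$-valued function on a punctured neighborhood of
$x_1\cup x_2$ in $X$. This holds over all of $Z$. On the divisor $\nu x=\{t^\nu=0\}$ we
have
$$\frac1w=-\sum_{i=0}^{\nu-1}t_1^{\nu-1-i}\,t^i.$$
This expression is regular on $Z$, and $1-a/w$ is a unit. Hence the restriction
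$g|_{\nu x}$, defined at first over $Z^\circ$, extends to all of $Z$.

Choose an \'etale neighborhood $(\Omega,e_0)$ of $b$ in $\Bun$, and a trivialization of
the universal bundle on a Zariski neighborhood of $(x,e_0)$ in $X\times\Omega$; see
\cite{DS}. We work on the open part of $\Omega\times Z$ where $x,x_1,x_2$ lie in this
neighborhood. It contains $e_0\times Z$.

For $e\in\Omega$ and $g\in C$, reglue the bundle $b_e$ by $g$ along $x_1\cup x_2$.
Transport the level structure at $\nu x$ by means of the extension of $g|_{\nu x}$. This
gives a point $b_e^g\in\Bun$, defined over all of $Z$. Over $Z^\circ$, the function $w$
is an \'etale coordinate near $x_1\cup x_2$. There the construction is an \'etale map
from $\Omega\times C$ to the Hecke stack, compatible with the sheaves $\cS$.

Let $\pi:Y\to Z$ be the scheme of pairs $(e,g)$ together with an isomorphism
$b_e^g\simeq\on{Frob}(b_e)$. It is separated and of finite type over $Z$, and it carries
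the pull-back of $\cS$ from $C$. Over $Z^\circ$ it is \'etale over the stack of shtukas.

The closed subscheme $\{a=0,\,g=1\}$ of $Y$ is \'etale over $Z_0=\{a=0\}$. The point
$e_0$, with the $\Fq$-structure of $b$, gives a connected component of it that is
isomorphic to $Z_0$. On this component, $\mathbf 1\to V^*\otimes V$ defines a section of
$R^0\pi_!\cS$ over $Z_0$. Since $Z$ and $Z_0$ are strictly henselian with the same closed
point, this section extends to $Z$.

Restrict it to $Z^\circ$ and apply the trace map for the \'etale morphism to the stack
of shtukas. We obtain a section of $\mathcal M$ over $Z^\circ$ whose restriction to
$\{a=0\}$ is $c(h)$.

\end{document}
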